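\documentclass{elsart}
\usepackage{amsmath,amssymb}
\begin{document}
\begin{frontmatter}
\title{On the subgroup growth of arithmetic groups with non-smooth centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\abstract Let $G$ be a simply connected, absolutely almost simple group over a global field of characteristic $p>0$, and let $\Gamma$ be an infinite $S$-arithmetic subgroup of $G$. We show that $\Gamma$ has $n^{(\gamma+o(1))\log_pn}$ congruence subgroups of index at most $n$, and we compute $\gamma$ for every type and every $p$. The main case is the one where the centre of $G$ is not smooth. The constant then depends on the type and on $p$, and is larger than $1/8$; it is $25/96$ for $SL_2$ in characteristic $2$ and $625/4136$ for $SL_3$ in characteristic $3$. For lattices with the congruence subgroup property, this answers a question of Salehi Golsefidy.
\endabstract
\keyword Reductive groups over local fields \sep congruence subgroups \sep subgroup growth
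\MSC 20E07 \sep 20G25 \sep 20G30
\endkeyword
\end{frontmatter}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\def\OO{\mathcal{O}}
\def\FF{\mathbb{F}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fz{\mathfrak{z}}
\def\fa{\mathfrak{a}}
\def\fn{\mathfrak{n}}
\def\fv{\mathfrak{v}}
\def\HH{\mathbf{H}}
\def\Ad{\operatorname{Ad}}
\def\Res{\operatorname{Res}}
\def\codim{\operatorname{codim}}

\section{Introduction}

Let $k$ be a global field of characteristic $p>0$, and let $G$ be a simply connected, absolutely almost simple $k$-group. We denote by $\Phi$ its absolute root system, by $l$ the rank of $\Phi$, by $D$ the dimension of $G$ and by $Z$ its centre. The finite group scheme $Z$ is smooth exactly when $p$ does not divide its order. The types $A_1$ and $B_2$ will always be called $C_1$ and $C_2$.

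Let $S$ be a finite set of places of $k$ such that $\prod_{v\in S}G(k_v)$ is not compact, and let $\Gamma=G(\OO_S)$ be the group of $S$-integral points of $G$ in some linear embedding. Let $c_n(\Gamma)$ be the number of congruence subgroups of $\Gamma$ of index at most $n$, and let $s_n(\Gamma)$ be the number of all its subgroups of index at most $n$.

Under some restrictions on $G$, Lubotzky \cite{lub} placed $\log c_n(\Gamma)$ between multiples of $(\log n)^2$ and $(\log n)^3$. Ab\'ert, Nikolov and Szegedy \cite{ans} showed that $(\log n)^2$ is the right order for split groups. They use the perfectness of the Lie algebra, which fails for $C_l$ in characteristic $2$. Salehi Golsefidy \cite{sg} treated non-split groups for $p\geq 5$, and asked whether $\log s_n/(\log n)^2$ has a limit for a given lattice of higher rank. Over number fields the growth is slower, and the corresponding limit was found in \cite{glp} and \cite{ln}, in general under the generalized Riemann hypothesis.

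In characteristic $p$, the principal congruence subgroups give the lower bound $(\frac18+o(1))(\log_pn)^2$ for $\log_pc_n(\Gamma)$, by a computation going back to Shalev \cite{sh}. Barnea and Guralnick \cite{bg} obtained an upper bound with the constant $\frac12$ for the first congruence subgroup of $SL_2(\FF_p[[t]])$, $p$ odd. They also noticed that the normal subgroups of the analogous group for $SL_d$ behave differently when $p$ divides $d$.

We will see that the limit always exists, and that a non-smooth centre changes its value. Set $\kappa=1$ if $Z$ is smooth. Otherwise let $\kappa$ be given by the following table, in which $P$ is the $p$-part of the exponent of $Z$:
\[\begin{array}{l|c|c}
\Phi&p&\kappa\\ \hline
A_{d-1},\ d\geq3&p\mid d&(d^2-2/p)/(d^2-2+1/P)\\
B_l,\ l\geq3&2&(4l^2+2l-1)/(4l^2-1)\\
C_l,\ l\geq1&2&(2l+3)/(2l+1)\\
D_l,\ l\geq4\mbox{ even}&2&D/(D-1)\\
D_l,\ l\geq5\mbox{ odd}&2&4D/(4D-3)\\
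E_6&3&235/232\\
E_7&2&266/265
\end{array}\]

We first prove a local result, in which the exponent $\kappa$ is optimal for split groups. Here $M'$ is the commutator subgroup of $M$, and $M^p$ is the subgroup generated by the $p$-th powers.

\begin{propo}\label{loc}
Let $F$ be a local field of characteristic $p$ with ring of integers $\OO$, let $G$ be a simply connected, absolutely almost simple $F$-group, and let $K$ be a compact open subgroup of $G(F)$. There is a constant $C$ such that every open subgroup $M$ of $K$ satisfies:
\[[M:M'M^p]\leq C[K:M]^\kappa,\qquad [M:M']\leq C[K:M]^{\kappa+1/4}.\]
If $G$ comes from a group over the residue field and $K=G(\OO)$, then $C$ depends only on $p$ and $\Phi$.
\end{propo}

The proof rests on an idea of Court\`es \cite{cou}. To classify the open normal subgroups of parahorics, he separates the weights of a maximal torus, and so describes a subgroup normalized by that torus as $T'U_f$, with $T'$ a subgroup of the torus and $f$ a concave function on the roots. He then studies $f$ through averages over families of roots whose sum is zero. Our group $M$ is not normalized by a torus, so we begin by transferring the problem to lattices in Lie algebras. A lattice can be replaced by one of the same volume which is the sum of its weight components, and averages over families with sum zero then give the exponent. The groups for which that exponent is attained are again of the form $T'U_f$.

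When $Z$ is not smooth, the commutator map is inseparable. We therefore view $G(F)$ inside isogenous groups, where it is a manifold over the subfield $F^P$ and has a fractional dimension over $F$. These dimensions account for the denominators in the table.

We then show that the subgroups of a finite group can be counted in its abelian sections, and we deduce the main result:

\begin{theo}\label{main}
Set $\gamma=\kappa^2/(4(\kappa+1))$. For every $G$ and every $p$, we have:
\[\log_pc_n(\Gamma)=\gamma\,(\log_pn)^2+O\left(\frac{(\log n)^2}{\log\log n}\right).\]
In particular, $\gamma>\frac18$ if and only if $Z$ is not smooth.
\end{theo}

The last section passes from congruence subgroups to all subgroups of finite index.

\section{Generalities}

\subsection{Notations}

Until the end of section \ref{sloc}, $F=\FF((\varpi))$ is a local field of characteristic $p$, $\OO=\FF[[\varpi]]$, $q=|\FF|$, and $G$ is an $F$-group as in proposition \ref{loc}. We call $G$ {\em constant} if it comes from a group over $\FF$. The Weyl group of $\Phi$ is denoted by $W$.

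Let $E$ be the maximal unramified extension of a finite Galois extension of $F$ splitting $G$; if $G$ is constant, we take the maximal unramified extension of $F$. Let $\pi$ be a uniformizer of $E$, and let $e$ be the ramification index of $E/F$. With $P$ as in the introduction, set $F_0=F^P$, $\OO_0=\OO^P$, $E_0=E^P$ and $\pi_0=\pi^P$. Since $E/F$ is separable, $E=F\otimes_{F_0}E_0$. The fields $E$ and $E_0$ contain their common residue field $\overline{\FF}$.

A quantity is {\em bounded} if it is bounded in terms of $G$, and in terms of $p$ and $\Phi$ alone when $G$ is constant. We write $a\lesssim b$ when $q^{a-b}$ is bounded.

\subsection{Lattices and slopes}

A {\em space} is a finite-dimensional $E_0$-vector space $X$ with a given $\OO_{E_0}$-lattice, called standard. Subspaces and quotients inherit standard lattices, and the standard lattice of $E$ is $\OO_E$. We set:
\[\dim X=\frac1P\dim_{E_0}X,\]
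which is the usual dimension when $X$ is an $E$-vector space. For a lattice $A$ in $X$, let $v(A)$ be its colength in the standard lattice, extended additively to the lattices which are not contained in it. The {\em slope} of $A$ is $\sigma(A)=v(A)/\dim X$; thus $\sigma(\pi_0A)=\sigma(A)+P$. For every subspace $Y$, we have:
\[v(A)=v(A\cap Y)+v(A\bmod Y).\]
If $u$ is a linear bijection between two spaces, $v(u)=v(uA)-v(A)$ does not depend on $A$.

Assume that $X$ and its standard lattice are graded by the characters of a torus, and fix a total order on the characters, compatible with addition. Let $A_\chi$ be the projection on $X_\chi$ of $A\cap\bigoplus_{\psi\geq\chi}X_\psi$. Then:
\begin{equation}\label{wt}
v(A)=\sum_\chi v(A_\chi).
\end{equation}
If a graded biadditive map sends $A\times B$ into $C$, it sends $A_\chi\times B_\psi$ into $C_{\chi+\psi}$. The family $(A_\chi)$ is our substitute for the pair $(T',f)$ of \cite{cou}.

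If $X$ has an $F_0$-form, we give an $\OO_0$-lattice $A$ of that form the volume $q^{-v(A)/e}$, where $v(A)$ is computed after extension of scalars. When $X$ is the Lie algebra of a smooth $F_0$-group, this determines a Haar measure on its $F_0$-points. For a compact set $N$ of such points, we write $\nu(N)=-e\log_q\operatorname{vol}(N)$.

\subsection{Inseparable isogenies}\label{siso}

Let $G_\natural$ be the quotient of $G$ by the identity component of $Z$, and let $G_\flat$ be its quotient by the $p$-torsion of $Z$. Let $\varphi:G\to G_1$ be one of the following isogenies:
\begin{itemize}
\item the identity, or the projection on $G_\natural$ or on $G_\flat$;
\item for $B_l$ and $p=2$, the map $Spin(Q)\to SO(Q)\to Sp_{2l}$ given by the action on the quotient by the radical of the polar form of $Q$.
\end{itemize}
Over $E$, $\varphi$ comes from an isogeny of split groups over $\FF_p$, with infinitesimal kernel. On the big cells, take as coordinates the root coordinates and the functions $\chi-1$, where $\chi$ runs through adapted bases of the two character groups. Then $\varphi$ reads:
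\begin{equation}\label{coord}
(x_1,\dots,x_D)\mapsto(x_1^{p_1},\dots,x_D^{p_D}),
\end{equation}
where every $p_j$ divides $P$. Let $(e_j)$ be the corresponding basis of $\fg_1=\operatorname{Lie}(G_1)\otimes E$. We consider the space:
\[\fg_1^*=\bigoplus_jE^{p_j}e_j,\qquad\dim\fg_1^*=\sum_j\frac1{p_j},\]
whose standard lattice consists of the vectors with integral coordinates. Let $\HH_1$ be the image of $\Res_{F/F_0}G$ in $\Res_{F/F_0}G_1$. It is a smooth $F_0$-group, of a kind studied in \cite{cgp}.

\begin{lemme}\label{iso}
The map $\varphi:G(F)\to\HH_1(F_0)$ is injective and open, and $\operatorname{Lie}(\HH_1)$ is an $F_0$-form of $\fg_1^*$.

Assume $G$ is constant. Then $\varphi$ preserves the measures. Moreover, let $L$ be the standard lattice of $\operatorname{Lie}(\HH_1)$, and for $i\geq1$ let $N(i)$ be the group of $g\in G(\OO)$ such that $\varphi(g)\equiv1$ modulo $\varpi^{Pi}$. Taking leading terms identifies $N(i)/N(i+1)$ with $L/\varpi^PL$.
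\end{lemme}

Injectivity holds because the kernel is infinitesimal. Over a finite Galois splitting field $E'$, (\ref{coord}) shows that $\HH_1$ meets the big cell in an open part of the linear space $\prod_j{E'}^{p_j}$, and that $\varphi$ is a homeomorphism between neighbourhoods of the identity. By injectivity, the preimage of a point fixed by the Galois group is fixed too. This gives the first assertion.

If $G$ is constant, $\varphi$ is defined over $\FF$. Since $\FF$ is perfect, its kernel is isomorphic as a scheme to the spectrum of $\FF[x_1,\dots,x_D]/(x_j^{p_j})$, which has $q^{\sum_j(Pi-Pi/p_j)}$ points in $\OO/\varpi^{Pi}$. Hence $\nu(N(i))=Pi\dim\fg_1^*$. For large $i$ this is also $\nu(\varphi(N(i)))$. By (\ref{coord}), $N(i)/N(i+1)$ embeds in $L/\varpi^PL$, and we have just seen that the two groups have the same order. $\Box$

If $G$ is not constant, $\varphi$ multiplies the measures by a factor depending only on $G$. In both cases, $\nu(\varphi(M))$ and $\nu(M)$ can be interchanged in an inequality $\lesssim$.

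Write $\fg=\operatorname{Lie}(G)\otimes E$, $\fg^*=\fg_\natural^*$ and $D^*=\dim\fg^*$. Let $\fh$ be the Cartan subalgebra of $\fg$, and let $e_\alpha$ and $h_\alpha$ be the usual root and coroot vectors. Number the coordinates so that, for $G_\natural$, we have $p_j>1$ exactly when $j\leq s$. These are torus coordinates, and $\fz=\operatorname{Lie}(Z)\otimes E$ has basis $e_1,\dots,e_s$. For $G_\flat$ the exponents are $p$ if $j\leq s$, and $1$ otherwise. The quotient $\fs=\fg/\fz$ is a subspace of both $\fg^*$ and $\fg^*_\flat$. Except for $B_l$ and $C_l$ with $p=2$, the definition of $\kappa$ amounts to:
\begin{equation}\label{kap}
\kappa=(D+s-2s/p)/D^*.
\end{equation}

As in \cite{pink}, we factor the commutator through a morphism $G_\natural\times G_\natural\to G$. Let $\partial_g:\fg_\natural\to\fg$ be the differential at $1$ of $x\mapsto[g,x]$; it lifts $\Ad(g)-1$. Let $X\mapsto\beta(X,\cdot)$ be the differential at $1$ of $g\mapsto\partial_g$. The alternating map $\beta:\fg_\natural\times\fg_\natural\to\fg$ is given, for $H,H'$ in the Cartan subalgebra of $\fg_\natural$, by:
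\[\beta(e_\alpha,e_{\alpha'})=[e_\alpha,e_{\alpha'}],\qquad\beta(H,e_\alpha)=\alpha(H)e_\alpha,\qquad\beta(H,H')=0.\]
The simple coroots form a basis of $\fh$, and the simple roots form a basis of the dual of the Cartan subalgebra of $\fg_\natural$. It follows that $X\mapsto\beta(X,\cdot)$ is injective, and that the values of $\beta$ on the standard lattice of $\fg^*$ span the standard lattice of $\fg$.

Similarly, $x\mapsto x^p$ factors through a morphism $G_\flat\to G$; let $\vartheta$ be its differential at $1$. This morphism is trivial on the root subgroups. On the torus it preserves the first $s$ coordinates and raises the others to the power $p$. Hence $\vartheta$ induces an isomorphism, respecting the standard lattices:
\[\fg_\flat^*/\fs\longrightarrow\fz^*=\bigoplus_{j\leq s}E^pe_j\subset\fg.\]

\section{Reduction to lattices}

Over an algebraic closure $\overline F$, the algebra $F\otimes_{F_0}\overline F$ is $\overline F[\varepsilon]/(\varepsilon^P)$. The groups $\HH_1$ and the morphisms above then come from objects over $\FF_p$ which depend only on $p$ and $\Phi$. We fix affine embeddings of these objects, so that it makes sense to speak of morphisms of bounded degree. Translations have bounded degree.

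In this section, $M$ is a compact open subgroup of $G(F)$.

\begin{lemme}\label{vol}
Let $\HH$ and $\HH'$ be groups of the same dimension, each a product of a bounded number of groups $\HH_1$ and additive groups. Let $\Psi:\HH\to\HH'$ be a morphism of $F_0$-varieties of bounded degree, such that $\Psi(1)=1$ and $d\Psi_1$ is bijective. For every compact open subgroup $N$ of $\HH(F_0)$, we have:
\[\nu(\Psi(N))\lesssim\nu(N)+v(d\Psi_1).\]
\end{lemme}

Let $J$ be the Jacobian of $\Psi$ with respect to invariant volume forms. It is a regular function of bounded degree, so its left translates span a space of bounded dimension. Let $\Omega$ be the subset of $N$ where $|J|$ is maximal.

As long as it is possible, choose $x_i\in N$ outside $z_1\Omega\cup\dots\cup z_{i-1}\Omega$, and then $z_i\in N$ such that $x_i\in z_i\Omega$. After division by a value of $J$ on $\Omega$, the matrix $(J(z_i^{-1}x_j))$ is integral, and its reduction is triangular and invertible. The translates $J(z_i^{-1}\cdot)$ are thus independent. Hence a bounded number of translates of $\Omega$ cover $N$, and $|J(1)|\operatorname{vol}(N)$ is at most a bounded multiple of $\int_N|J|$.

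A point where $J\neq0$ is isolated in its fibre, and by B\'ezout's theorem a fibre has a bounded number of isolated points. By the change of variables formula, $\int_N|J|$ is at most a bounded multiple of $\operatorname{vol}(\Psi(N))$. $\Box$

\begin{coro}\label{tan}
Let $\iota$ be a morphism of bounded degree from $\HH_1$ to an $F_0$-vector space, such that $\iota(1)=0$ and $d\iota_1$ is injective. Let $\fa_\iota$ be the $\OO_0$-module spanned by $\iota(\varphi(M))$. Then $B_\iota=d\iota_1^{-1}(\fa_\iota)$ is a lattice, and $v(B_\iota)\lesssim\nu(M)$.
\end{coro}

The module $\fa_\iota$ is finitely generated because $M$ is compact, and $F_0\fa_\iota$ contains the image of $d\iota_1$ because $\varphi(M)$ is open. So $B_\iota$ is a lattice, and $d\iota_1$ identifies it with a direct summand of $\fa_\iota$. Composing $\iota$ with a projection on that summand, we get a morphism $\HH_1\to\operatorname{Lie}(\HH_1)$ which sends $\varphi(M)$ into $B_\iota$ and whose differential is the identity. Lemma \ref{vol} applies to it. $\Box$

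We will use the following theorem of Derksen and Makam \cite[theorem 1.8]{dm}, combined with the description of the null cone in \cite{king}. Let $u_1,\dots,u_m$ be linear maps between two vector spaces of dimension $n$ over an algebraically closed field, such that $\dim\sum_ju_jU\geq\dim U$ for every subspace $U$. Then $\sum_ju_j\otimes Y_j$ is invertible for some $n\times n$ matrices $Y_j$. The next lemma is a form of Hirai's duality for degrees of determinants \cite{hir}, with coefficients in $\FF_p$.

\begin{lemme}\label{mat}
Let $X,X'$ be spaces of the same bounded dimension, with $F_0$-forms. Let $\mathcal A$ be a set of $F_0$-rational linear maps $X\to X'$, spanning a finitely generated $\OO_0$-module $\fa$. Assume that for every lattice $L$ in $X$, $\fa L$ is a lattice and $v(\fa L)\leq v(L)+c$. Then there are a bounded integer $r$, a bounded number of elements $u_j$ of $\mathcal A$, and $r\times r$ matrices $Y_j$ over $\FF_p$, such that $u=\sum_ju_j\otimes Y_j$ is bijective and $v(u)\leq rc$.
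\end{lemme}

Choose in $\mathcal A$ a basis $(u_j)$ of $\fa$, and choose $L$ such that $v(\fa L)-v(L)$ is maximal. The maps $\bar u_j:L/\pi_0L\to\fa L/\pi_0\fa L$ satisfy the hypothesis of the theorem just quoted, since the inverse image of a subspace violating it would contradict the choice of $L$. So $\det(\sum_j\bar u_j\otimes Y_j)$ is a nonzero polynomial of degree $n^2$ in the entries of the $Y_j$, where $n=\dim_{E_0}X$.

Let $t\geq1$ be minimal with $tn^2<p^t$. The polynomial vanishes at a proportion at most $n^2/p^t$ of the points over $\FF_{p^t}$. Hence there is such a point $(Y_j)$ none of whose $t$ conjugates is a zero. View the $Y_j$ as $\FF_p$-linear maps, of size $r=tn$. Over $\overline{\FF}$ they are simultaneously similar to the direct sums of their conjugates. Therefore $u$ maps $L^r$ onto $(\fa L)^r$. $\Box$

A pair of lattices $\Lambda\subset\fg^*$, $\Lambda'\subset\fg$ will be called {\em admissible} if $\Lambda'$ contains $\beta(\Lambda,\Lambda)$, and contains $\partial_g\Lambda$ for every $g\in M$.

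\begin{propo}\label{tr}
Let $w>0$ be a rational number depending only on $p$ and $\Phi$.
\begin{itemize}
\item[(i)] Assume $wD^*>D$, and $v(\Lambda')\leq wv(\Lambda)+c$ for every admissible pair. Then $M'$ is open and $\nu(M')\lesssim w\nu(M)+c$.
\item[(ii)] Assume $wD^*+\dim\fg_\flat^*>D$, and $v(\Lambda')\leq wv(\Lambda)+v(\Lambda_1)$ for every admissible pair and every lattice $\Lambda_1\subset\fg_\flat^*$ such that $\Lambda'$ contains $\beta(\Lambda,\Lambda_1\cap\fs)$ and $\vartheta\Lambda_1$. Then $\nu(M'M^p)\lesssim(w+1)\nu(M)$.
\end{itemize}
\end{propo}

We treat both assertions together. In case (i), omit everything which involves $\fg^*_\flat$ or $\Lambda_1$; in case (ii), set $c=0$.

Let $\iota$ be the map $g\mapsto\partial_g$ on $\HH_\natural$, and let $B\subset\fg^*$ be obtained from $B_\iota$ by extension of scalars. Let $r_0$ be the denominator of $w$, and set:
\[X=(\fg^*)^{wr_0}\oplus(\fg_\flat^*)^{r_0},\qquad X'=\fg^{r_0}\oplus E_0^{r_1},\]
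where $r_1>0$ makes the dimensions equal. Let $\mathcal A$ be the set of block matrices having a single nonzero block, of one of the following kinds:
\begin{itemize}
\item $\partial_g$, with $g\in M$, from a factor $\fg^*$ to a factor $\fg$;
\item $\vartheta$, or the composite of $\fg_\flat\to\fg_\natural$ with such a $\partial_g$, from a factor $\fg_\flat^*$ to a factor $\fg$;
\item $\xi\circ d\iota_1$, where $\xi$ is a linear form with integral values on $\fa_\iota$, from a factor $\fg^*$ to a factor $E_0$.
\end{itemize}

Let $L$ be a lattice in $X$. Let $\Lambda$ be the sum of its projections on the factors $\fg^*$, and $\Lambda_1$ the sum of its projections on the factors $\fg^*_\flat$. Scaling $L$ does not change $v(\fa L)-v(L)$, so we may assume $\Lambda\subset B$ and $\Lambda\not\subset\pi_0B$. Then $\fa L={\Lambda'}^{r_0}\oplus\OO_{E_0}^{r_1}$, where $\Lambda'$ is spanned by the images of $\Lambda$ and $\Lambda_1$ under the blocks of the first two kinds.

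For $Y\in\Lambda\subset B$, the map $\beta(Y,\cdot)$ is an integral combination of the $\partial_g$. Hence $\Lambda'$ contains $\beta(\Lambda,\Lambda)$ and $\beta(\Lambda,\Lambda_1\cap\fs)$. In particular it is a lattice, and the hypothesis gives:
\[v(\fa L)=r_0v(\Lambda')\leq wr_0v(\Lambda)+r_0v(\Lambda_1)+r_0c\leq v(L)+r_0c.\]

Lemma \ref{mat} now provides $u:X^r\to{X'}^r$ with $v(u)\leq rr_0c$. The blocks above are the differentials at $1$ of the maps $x\mapsto[g,x]$, $x\mapsto x^p$ and $x\mapsto\xi(\iota(x))$. Multiplying (or adding) these maps, with exponents between $0$ and $p-1$ given by the $Y_j$, we obtain a morphism of bounded degree:
\[\Psi:\HH_\natural^{wrr_0}\times\HH_\flat^{rr_0}\longrightarrow(\Res_{F/F_0}G)^{rr_0}\times\mathbb G_a^{rr_1}\]
whose differential at $1$ is $u$. It sends the product of the images of $M$ into $M_1^{rr_0}\times\OO_0^{rr_1}$, where $M_1=M'$ in case (i) and $M_1=M'M^p$ in case (ii). By lemma \ref{vol}, the group $M_1$ contains a compact set of positive measure, hence is open, and satisfies the required inequality. $\Box$

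\section{Families of roots with sum zero}

For a nonzero finitely generated $\OO_{E_0}$-submodule $I$ of $E$, let $m(I)$ be the least valuation of its elements.

\begin{lemme}\label{one}
\begin{itemize}
\item[(i)] If $I$ is a lattice in $E^{p^a}$, with $p^a$ dividing $P$, then $m(I)\leq\sigma(I)$.
\item[(ii)] If $J$ is a lattice in $E$, then $v(IJ)\leq m(I)+v(J)$.
\item[(iii)] If $I$ and $J$ are lattices in $E$, then $IJ\supset\pi^{v(I)+v(J)}\OO_E$.
\end{itemize}
\end{lemme}

For (i), $I$ is contained in $\pi^{m(I)}\OO_E\cap E^{p^a}$, whose slope is $m(I)$. For (ii), multiply $J$ by a single element of $I$. For (iii), we may assume $I,J\subset\OO_E$. Exactly $v(I)$ natural numbers are not valuations of elements of $I$, and likewise for $J$. If $n\geq v(I)+v(J)$, one of the $n+1$ decompositions $n=i+j$ avoids both exceptional sets. So the lattice $IJ$ has elements of every such valuation, which proves the inclusion. $\Box$

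Call a finite family of vectors in an $\overline{\FF}$-vector space $U$ {\em balanced} if every subspace $U'$ contains a proportion at most $\dim U'/\dim U$ of them. This holds as soon as there is a random basis of $U$, drawn from the family, which contains every member with the same probability. Two cases will be used:
\begin{itemize}
\item a spanning family on which $W$ acts transitively: translate one basis by a random element of $W$;
\item the roots, or the coroots, when $Z$ is smooth: take a random basis of $\Phi$. Indeed, the number of roots of a given length is the Coxeter number times the number of simple roots of that length.
\end{itemize}

\begin{lemme}\label{car}
\begin{itemize}
\item[(i)] Let $\ft=\bigoplus_jE^{p_j}e_j$, and let $\ft_i$ be the $\overline{\FF}$-span of the $e_j$ such that $p_j\mid i$. Let $(\omega)$ be a family of linear forms defined over $\overline{\FF}$, whose restrictions to every nonzero $\ft_i$ are balanced. For every lattice $A$ in $\ft$, the mean of the $m(\omega(A))$ is at most $\sigma(A)$.
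\item[(ii)] Let $U_0\subset U$ be $\overline{\FF}$-vector spaces, and let $(h)$ be a family of vectors which is balanced in $U$ and in $U/U_0$. If a lattice $C$ in $(E\otimes U)/(E^p\otimes U_0)$ contains the image of $\pi^{c(h)}\OO_Eh$ for every $h$, then $\sigma(C)$ is at most the mean of the $c(h)$.
\end{itemize}
\end{lemme}

Multiplying by a power of $\pi_0$, we may assume that $A$ lies in the standard lattice and that $c(h)\geq0$.

For (i), let $A(i)\subset\ft_i$ be the space of coefficients of $\pi^i$ in the elements of $A$ of valuation at least $i$. The forms such that $m(\omega(A))>i$ vanish on $A(i)$, so $\codim A(i)$ is at least $\dim\ft_i$ times their proportion. Hence $v(A)=\sum_{i\geq0}\codim A(i)$ is at least the mean of:
\[\sum_{0\leq i<m(\omega(A))}\dim\ft_i=\sum_j\left\lceil\frac{m(\omega(A))}{p_j}\right\rceil\geq m(\omega(A))\dim\ft.\]

For (ii), the coefficients of $\pi^i$ lie in $U_{(i)}=U/U_0$ if $p\mid i$, and in $U_{(i)}=U$ otherwise. The vectors with $c(h)\leq i$ span a subspace whose codimension is at most $\dim U_{(i)}$ times the proportion of the other vectors. Hence $v(C)$ is at most the mean of:
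\[\sum_{0\leq i<c(h)}\dim U_{(i)}\leq c(h)\left(\dim U-\frac{\dim U_0}p\right).\]
$\Box$

\begin{propo}\label{slope}
Assume that $\Phi$ is not of type $B_l$ or $C_l$ if $p=2$. Let $A$ be a lattice in $\fs$ or in $\fg^*$, let $B$ be a lattice in $\fg^*$, and let $C$ be a lattice in $\fg$ or in $\fg/\fz^*$ containing the image of $\beta(A,B)$. Then:
\[\sigma(C)\leq\sigma(A)+\sigma(B).\]
\end{propo}

Let $a$ be the mean of the $v(A_\alpha)$, $\alpha\in\Phi$, and let $a_0=\sigma(A_0)$. Define $b,b_0,c,c_0$ in the same way. Either $Z$ is smooth, or $\Phi$ is simply-laced and $W$ is transitive on it. In both cases lemma \ref{car} applies to the roots and the coroots.

By lemma \ref{one}, $C_0$ contains the image of $\pi^{v(A_\alpha)+v(B_{-\alpha})}\OO_Eh_\alpha$. The same lemma gives $v(C_\alpha)\leq v(A_\alpha)+m(\alpha(B_0))$, and the symmetrical inequality. So lemma \ref{car} yields:
\begin{equation}\label{i1}
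c_0\leq a+b,\qquad c\leq a+b_0,\qquad c\leq a_0+b.
\end{equation}
We claim that if $\Phi$ is not $C_1$ or $C_2$, we also have:
\begin{equation}\label{i2}
c\leq a+b.
\end{equation}

Let $(\alpha,\alpha',\alpha'')$ be roots with sum zero, whose three structure constants are prime to $p$. Then $v(C_{-\alpha''})\leq v(A_\alpha)+v(B_{\alpha'})$. To get (\ref{i2}), we need a probability measure on such triples for which each of the three terms is uniformly distributed in $\Phi$. After averaging over $W$ and over permutations, the only condition is that short roots occur in the same proportion as in $\Phi$. There is nothing to check if $\Phi$ is simply-laced. Otherwise a triple has $0$, $2$ or $3$ short roots, and we mix two kinds as follows:
\[\begin{array}{l|c|c}
\Phi&\mbox{proportion of short roots}&\mbox{short roots in the triples}\\ \hline
B_l,\ l\geq3,\ p\neq2&1/l&0\mbox{ or }2\\
C_l,\ l\geq3,\ p\neq2&1-1/l&2\mbox{ or }3\\
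F_4,\mbox{ or }G_2\mbox{ with }p\neq2&1/2&0\mbox{ or }3\\
G_2,\ p=2&1/2&0\mbox{ or }2
\end{array}\]
The structure constants involved are $\pm1$ or $\pm2$ in the first three lines (only $\pm1$ for $F_4$), and $\pm1$ or $\pm3$ in the last one. The claim follows.

By (\ref{wt}), we have $\sigma(A)=(1-x)a+xa_0$, $\sigma(B)=(1-y)b+yb_0$ and $\sigma(C)=(1-z)c+zc_0$, where $x,y,z\leq l/D\leq\frac13$. Add the inequalities (\ref{i1}) with the weights $z,y,x$, and (\ref{i2}) with the weight $1-x-y-z$. This gives the result. It also covers $C_1$, for which the last weight is zero.

There remains $C_2$, with $p\neq2$. Denote by the indices $L$ and $S$ the means over the long and the short roots. The roots of each length, and their coroots, are balanced, and every short root is the sum of a long root and a short one. We get as above:
\[2c_L\leq a_L+b_L+a_0+b_0,\quad2c_S\leq a_L+b_L+a_S+b_S,\quad c_0\leq a_S+b_S.\]
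Twice the sum of these inequalities is $v(C)\leq v(A)+v(B)$. $\Box$

\section{Proof of the proposition \ref{loc}}\label{sloc}

If $G$ is constant, $G(\OO)$ has volume $|G(\FF)|/q^D\geq2^{-D}$. In all cases, it is then enough to show that every compact open subgroup $M$ satisfies:
\[\nu(M'M^p)\lesssim(1+\kappa)\nu(M),\qquad\nu(M')\lesssim(1+\kappa')\nu(M),\]
for some constant $\kappa'\leq\kappa+\frac14$.

\subsection{The main case}

Assume that proposition \ref{slope} applies. For an admissible pair it gives $v(\Lambda')\leq(2D/D^*)v(\Lambda)$. By proposition \ref{tr}(i), we can take $\kappa'=2D/D^*-1$. Since $D-D^*\leq s$, (\ref{kap}) gives:
\[\kappa'-\kappa=(D-D^*-s+2s/p)/D^*\leq s/D^*\leq\frac17.\]

Now let $\Lambda_1$ be as in proposition \ref{tr}(ii). As $\Lambda'$ contains $\vartheta\Lambda_1$, we have:
\[v(\Lambda'\cap\fz^*)\leq v(\Lambda_1)-v(\Lambda_1\cap\fs).\]
By proposition \ref{slope}, the slope of $\Lambda'\bmod\fz^*$ is at most $\sigma(\Lambda_1\cap\fs)+\sigma(\Lambda)$, and also at most $2\sigma(\Lambda)$. The dimension of $\fg/\fz^*$ is $(D-s)+(s-s/p)$. Using these two terms as weights, we get:
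\[v(\Lambda'\bmod\fz^*)\leq v(\Lambda_1\cap\fs)+(D+s-2s/p)\sigma(\Lambda).\]
Hence $v(\Lambda')\leq v(\Lambda_1)+\kappa v(\Lambda)$, and proposition \ref{tr}(ii) applies with $w=\kappa$.

In the two remaining cases we have $p=P=2$, and we will obtain $\kappa'=\kappa$, which implies both inequalities.

\subsection{The type $C_l$ in characteristic $2$}

Over $E$ we have $G=Sp(V)$, the weights of $V$ being the $\pm\varepsilon_i$. Let $\fn\subset\fg$ be the sum of $\fh$ and of the short root spaces. It is stable under $G$, and $\fg/\fn$ is the Frobenius twist $V^{(2)}$; in particular $[\fg,\fg]\subset\fn$. Set $R=2l(l-1)$, the number of short roots, and:
\[w=1+\frac1{2l},\qquad w'=\frac{2l^2+2l-1/2}D.\]
As $D=2l^2+l$, we have $w+w'=1+\kappa$, $w'\geq1$ and $wD^*>D$.

Apply corollary \ref{tan} to $G_1=G$ and $\iota(g)=(\partial_g,g-1)$, where $g-1$ is taken in the central simple algebra which defines $G$. We obtain a lattice $B\subset\fg$ with $v(B)\lesssim\nu(M)$. By proposition \ref{tr}(i), it suffices to prove that every admissible pair satisfies:
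\begin{equation}\label{goal}
v(\Lambda')\leq wv(\Lambda)+w'v(B).
\end{equation}

Set $A=\Lambda\cap\fs$ and $C=\Lambda'\cap\fn$. Let $\Lambda_V$ and $\Lambda'_V$ be the images of $A$ and $\Lambda'$ in $V^{(2)}$, and let $x$ and $x'$ be their slopes. Let $y$ be the slope of the image of $\Lambda$ in $\fg^*/\fs$, a space of dimension $\frac12$. Thus:
\[v(\Lambda)=v(A)+y/2,\qquad v(\Lambda')=v(C)+2lx'.\]
We denote by $b_L,b_S,b_0$ the mean slopes of the components of $B$ on the long roots, the short roots and the weight zero, and similarly for $A$ and $C$. For $l=1$, the terms with a factor $l-1$ are omitted. Let $b$ be the least of $b_L,b_S,b_0$.

We first bound $x'$. The generator of $\fg_\natural/\fs$ takes the value $1$ on every long root, so it acts through $\beta$ as the identity of $V^{(2)}$, while $\fs$ acts as zero. Since $\beta(\Lambda,A)\subset\Lambda'$, this gives $x'\leq x+y$.

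The endomorphisms $Y$ of $V$ such that $Y^{(2)}\Lambda_V\subset\Lambda'_V$ form an $\OO_E$-module. By admissibility it contains $g-1$ for every $g\in M$, hence it contains $B$. The map $(Y,u)\mapsto Y^{(2)}u$ is biadditive, and is graded once the weights of $Y$ are doubled. So if $\varepsilon$ and $\varepsilon+\alpha$ are weights of $V$, we have:
\[v((\Lambda'_V)_{2\varepsilon+2\alpha})\leq v((\Lambda_V)_{2\varepsilon})+2v(B_\alpha).\]
The same holds for $\alpha=0$, with $m(\varepsilon(B_0))$ in place of $v(B_\alpha)$. Averaging over $W$, and using lemma \ref{car}(i) for the weights of $V$, we obtain $x'\leq x+2b$. We combine the two bounds on $x'$ with the weights $w/2$ and $2l-w/2$:
\begin{equation}\label{c1}
2lx'\leq2lx+wy/2+(4l-w)b.
\end{equation}

We now bound $v(C)$. The lattice $C$ contains $\beta(A,A)$ and, by the definition of $B$, the values of $\beta$ on $(B\bmod\fz)\times A$. The short roots span the dual of $\fh/\fz$, so $c_S\leq a_S+a_0$ by lemmas \ref{one} and \ref{car}(i). The triples of roots with sum zero give $c_S\leq a_S+b_*$, where $b_*=b_L$ if $l=2$ and $b_*=b_S$ if $l\geq3$; the structure constants used here are $\pm1$. Finally, the coroots of any basis of $\Phi$ form a basis of $\fh$, and averaging over the bases gives:
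\[lc_0\leq a_L+b_L+(l-1)(a_S+b_S).\]
Give the two bounds on $c_S$ the weights $w(l-1)$ and $(2l-w)(l-1)$, whose sum is $R$. We obtain:
\begin{align*}
v(C)\leq{}&(w-1)v(A)+\big(Ra_S+(l-1)a_0\big)\\
&+(2l-w)(l-1)b_*+b_L+(l-1)b_S.
\end{align*}
The components of $A\cap(\fn/\fz)$ are contained in those of $A$. Therefore:
\[Ra_S+(l-1)a_0\leq v(A\cap(\fn/\fz))=v(A)-2lx.\]
Adding (\ref{c1}), we find:
\[v(\Lambda')\leq wv(\Lambda)+(2l-w)(l-1)b_*+b_L+(l-1)b_S+(4l-w)b.\]
The coefficients of the last four terms add up to $w'D$. Leaving $b$ aside, the total coefficient of $b_L$ is at most $2l$, and that of $b_S$ is at most $R$. Since $w'\geq1$ and $b$ is the least of the three means, the sum of these four terms is at most $w'(2lb_L+Rb_S+lb_0)=w'v(B)$. This proves (\ref{goal}).

\subsection{The type $B_l$ in characteristic $2$}

Here $l\geq3$. Let $G_1=Sp(V)$ be the last group of section \ref{siso}, and let $\psi:\fg_\natural\to\fg_1$ be the differential of $G_\natural\to G_1$. Its kernel $\fv$ is the sum of the short root spaces of $\fg_\natural$. The weights of $\fv$ form the single orbit $\{\pm\varepsilon_i\}$, so $\fv$ is isomorphic to $V$ as a $G$-module. The map $\psi$ identifies the two Cartan subalgebras, and sends the long root spaces onto the short root spaces of $\fg_1$. Below, the indices $L$ and $S$ refer to the roots of $G_1$.

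Set $R=2l(l-1)$ and $\lambda=l-\frac12$, so that $\dim\fg_1^*=R+l+\lambda=2l^2-\frac12$. Set also:
\[w=1+\frac1l,\qquad w'=\frac{2l^2-w\lambda}{2l^2-1/2}.\]
Then $w+w'=1+\kappa$, $0<w'<1$ and $wD^*>D$.

Apply corollary \ref{tan} to $\HH_1$ and $\iota(g)=(g-1,\Ad(g)-1)$. We obtain a lattice $B\subset\fg_1^*$ with $v(B)\lesssim\nu(M)$, and again it suffices to prove (\ref{goal}).

Let $\overline{\Lambda'}$ be the image of $\Lambda'$ in $\fg_\natural$, and set $A=\psi(\Lambda)$ and $C=\psi(\overline{\Lambda'})$. Let $x$ and $x'$ be the slopes of $\Lambda\cap\fv$ and $\overline{\Lambda'}\cap\fv$, and let $z=v(\Lambda'\cap\fz)$. With the same notations as before for the mean slopes, we have:
\begin{align*}
v(\Lambda)&=2lx+Ra_S+\lambda a_0,\\
v(B)&=Rb_S+lb_L+\lambda b_0,\\
v(\Lambda')&=z+2lx'+Rc_S+(l-1)c_0.
\end{align*}

By admissibility and the definition of $B$, the lattice $C$ contains $[A,A]$ and $[A,B]$, and both $A$ and $B$ map $\Lambda\cap\fv$ into $\overline{\Lambda'}\cap\fv$. Moreover, $\beta$ restricts to a form $\fv\times\fv\to\fz$, which pairs the opposite weights with coefficient $1$. Apply lemma \ref{one} to these pairings and average over $W$. For the components of weight zero, use lemma \ref{car}(i) with the weights of $V$, and lemma \ref{car}(ii), with $U_0=0$, for the coroots of the short roots of $G_1$. We get the following inequalities, listed with the weights we give them:
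\[\begin{array}{l|l}
z\leq2x&1\\
x'\leq x+a_0&w\lambda\\
x'\leq x+b_0&w'\lambda\\
x'\leq x+b_S&2l-(w+w')\lambda\\
c_0\leq a_S+b_S&l-1\\
c_S\leq2a_S&l-1\\
c_S\leq a_S+b_L&w'l\\
c_S\leq a_S+b_S&R-(l-1)-w'l
\end{array}\]
The weights are positive, because $(w+w')\lambda=2l-1+l/(2l+1)$ and $w'<1$. The left-hand sides add up to $v(\Lambda')$. On the right, the coefficients of $x,a_S,a_0$ are $2lw,Rw,\lambda w$, and those of $b_L,b_0$ are $lw',\lambda w'$. The coefficient of $b_S$ is $2l^2-w\lambda-w'(\lambda+l)=Rw'$. This is (\ref{goal}), and proposition \ref{loc} is proved. $\Box$

\section{Subgroups of finite groups}

This section is independent of the previous ones. As in the method of Kleitman and Winston \cite{kw}, we enclose each object to be counted in a container described by few data.

\begin{propo}\label{fin}
There is an absolute constant $c$ with the following property. Let $\Pi$ be a group of order at most $2^N$, with $N\geq2$. Let $n\geq1$, and set $n'=2^{\sqrt N}n$. Then:
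\[s_n(\Pi)\leq2^{cN^2/\log N}\max_{M\leq\Pi}s_{n'/[\Pi:M]}(M/M').\]
\end{propo}

We may assume that $N$ is large. Let $m=\lfloor N^a\rfloor$, and call a quantity {\em small} if its logarithm is at most a fixed power of $m$. We choose the absolute constant $a>0$ so that the finitely many small quantities met below are at most $2^{\sqrt N}$. We will use three classical facts about finite groups:
\begin{itemize}
\item[(F1)] a symmetric subset $X$ containing $1$, of density at least $1/(2m)$, generates a subgroup of index at most $2m$, which is equal to $X^{6m}$ (the sets $x_iX$, with $x_i\in X^{3i+1}\setminus X^{3i}$, are disjoint);
\item[(F2)] if all conjugacy classes have at most $t$ elements, the commutator subgroup has order at most $t^{(3+5\log_2t)/2}$ \cite{nvl};
\item[(F3)] a normal subset made of $m$ elements of order at most $t$ generates a group of order at most $t^m$ (Dietzmann's lemma).
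\end{itemize}

Let $H$ be a subgroup of $\Pi$. The first lemma is a quantitative relative of Schlichting's theorem \cite{sch}, and the next two borrow from P.~M. Neumann's argument in \cite{neu}.

\begin{lemme}\label{f1}
There are subgroups $R\leq L\leq H$ and a small number $\lambda$ such that $R$ is normal in $H$, $L$ is generated by $O(N/\log N)$ elements, and $[\langle L,h_1,\dots,h_j\rangle:R]\leq\lambda m^j$ for all $j\geq0$ and all $h_1,\dots,h_j\in H$.
\end{lemme}

Choose an integer $r$ and a subgroup $K$ of $H$ generated by $r$ elements, so that $|K|m^{-r}$ is maximal. Then $r\leq N/\log_2m$, and adding $j$ generators multiplies the order of $K$ by at most $m^j$. In particular $|K\cap K^h|\geq|K|/m$ for every $h\in H$.

Let $f(x)$ be the proportion of the $h\in H$ such that $x\in K^h$. The sum of $f$ is $|K|$, and its sum over $K$ is at least $|K|/m$. The set $X$ where $f\geq1/(2m)$ is normal in $H$, and satisfies $|X|\leq2m|K|$ and $|X\cap K|\geq|K|/(2m)$. Let $Y$ be the normal set of those $y$ for which $|X\cap yX|\geq|K|/(8m^2)$. Since $\sum_{y\in K}|X\cap yX\cap K|=|X\cap K|^2$, we have $|Y|\geq|K|/(8m^2)$.

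Take $t=O(m\log m)$ random elements $g_i$ of $H$. The expected number of elements of $X$ lying in no $K^{g_i}$ is at most $2m|K|(1-1/(2m))^t<|K|/(16m^2)$. Fix $g_i$ achieving this bound, and set $L=\langle K,g_1,\dots,g_t\rangle$. Every $y\in Y$ is then a quotient of two elements of $X\cap L$. We can take $R=\langle Y\rangle$ and $\lambda=8m^{t+2}$. $\Box$

\begin{lemme}\label{f2}
There are normal subgroups $R\leq B\leq H_1$ of $H$ such that $[B:R]$ is small, $[H:H_1]\leq2m$ and $H_1/B$ is abelian.
\end{lemme}

We work in $H/R$, where $j$ elements generate a group of order at most $\lambda m^j$. Let $j_0$ be minimal with $2^{j_0}>\lambda m^{2m}$. The number $J=4m^2\lambda m^{2m+j_0}$ is small. Let $X$ be the set of elements which have at most $J$ conjugates.

Suppose there are $u_1,\dots,u_{2m}$ such that $u_i^{-1}u_{i'}\notin X$ for $i\neq i'$. Let $V$ be generated by the $u_i$ and fewer than $j_0$ other elements. For a random $g$, each relation $g^{-1}u_i^{-1}u_{i'}g\in V$ has probability less than $|V|/J\leq1/(4m^2)$. For some $g$ the cosets $u_igV$ are therefore distinct, and $|\langle V,g\rangle|\geq2m|V|$. After $j_0$ steps we get $(2m)^{j_0}\leq\lambda m^{2m+j_0}$, which is false.

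Hence fewer than $2m$ translates of $X$ cover $H/R$. By (F1), the elements of $H_1/R=\langle X\rangle$ have at most $J^{6m}$ conjugates. By (F2), we can take $B=H_1'R$. $\Box$

\begin{lemme}\label{f3}
Let $Q$ be a group of order at most $2^N$. There is a list of $2^{O(N^2/\log N)}$ subgroups of $Q$ with the following property: for every abelian subgroup $A$ whose elements have order at most $\lambda m$, some member $\overline M$ of the list is such that $|\overline M'|$ and $[A:A\cap\overline M]$ are small.
\end{lemme}

Choose $r$ and $r$ elements of $A$, with centralizer $C$ in $Q$, so that $|C|m^r$ is minimal. Then $r\leq N/\log_2m$, and every element of $A$ has at most $m$ conjugates under $C$. Counting the commuting pairs in $A\times C$, we see that the $x\in C$ such that $[A:Z_A(x)]\leq2m$ have density at least $1/(2m)$. By (F1), they generate a subgroup $T\supset A$ of index at most $2m$ in $C$, and $[A:Z_A(x)]\leq(2m)^{6m}$ for every $x\in T$.

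Let $b\in A$ have the largest number of conjugates under $T$, and write these conjugates $b^{x_i}$. The subgroup $A_1$ of $A$ centralizing all the $x_i$ has small index. By (F3), the normal subgroup $T_1$ of $T$ generated by the $b^{x_i}$ has small order. For $u\in A_1$, the elements $ub^{x_i}$ are distinct conjugates of $ub$, hence they are all of them. So for every $x\in T$ we have $u^xb^x=ub^{x_i}$ for some $i$, and $u^{-1}u^x\in T_1$.

Let $\overline M$ be the inverse image of the centre of $T/T_1$. It contains $A_1$, and $\overline M'\leq T_1$. It is determined by the $r$ chosen elements, by $b$ and by $T$. There are at most $((2m)!)^N$ choices for $T$, which is a point stabilizer in an action of $C$ on $2m$ points. $\Box$

We can now prove the proposition. The group $LB$ has $O(N/\log N)$ generators, and $B$ is normal of small index in it. So $B$ is reached from $LB$ by taking a maximal normal subgroup at most $\sqrt N$ times. There are at most $2^N$ choices each time, since a maximal normal subgroup is the kernel of an irreducible character. Hence there are $2^{O(N^2/\log N)}$ possibilities for $B$.

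Apply lemma \ref{f3} to $Q=N_\Pi(B)/B$ and $A=H_1/B$, and let $M\leq\Pi$ be the inverse image of $\overline M$. The group $H_0=H\cap M$ contains $B$ and has small index in $H$. If $[\Pi:H]\leq n$, there are at most $s_{n'/[\Pi:M]}(M/M')$ possibilities for $H_2=H_0M'$.

Given $B$, $M$ and $H_2$, fix $N$ generators of $H_2/B$. The group $H_0/B$ is generated by suitable translates of them by elements of $\overline M'$, together with at most $\sqrt N$ elements of $\overline M'$. Finally, $H$ is generated by $H_0$ and at most $\sqrt N$ other elements. These last choices number $2^{O(N^{3/2})}$, and the proposition is proved. $\Box$

\section{Proof of the theorem \ref{main}}

We return to the global field $k$. By strong approximation \cite{pra}, the congruence subgroups of $\Gamma$ correspond, with the same indices, to the open subgroups of a compact open subgroup of the restricted product of the $G(k_v)$, $v\notin S$. By Chebotarev's theorem, $G$ splits at some place outside $S$. The theorem is thus a case of the following statement, in which $s_n$ counts open subgroups.

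\begin{propo}\label{adel}
Let $\Sigma$ be a set of places, containing one at which $G$ splits. Let $K$ be a compact open subgroup of the restricted product of the $G(k_v)$, $v\in\Sigma$. With $x=\log_pn$, we have:
\[\log_ps_n(K)=\gamma x^2+O(x^2/\log x).\]
\end{propo}

\subsection{The lower bound}

Let $F=k_v$ be a completion at which $G$ splits, and let $G(m)$ be the principal congruence subgroup of level $m$ in $G(\OO)$. We take $m$ large and divisible by $pP$.

\begin{lemme}
There are a constant $\delta>0$ and open subgroups $M_m$ of $G(\OO)$, shrinking to $1$, such that $M_m$ has index $q^{\delta m+O(1)}$ and has an elementary abelian quotient of order at least $q^{\kappa\delta m}$.
\end{lemme}

Assume first that (\ref{kap}) holds. In the coordinates of section \ref{siso} for $G_\natural$, let $T'$ be the subgroup $\prod_j(1+\varpi^{m/p_j}\OO)$ of the maximal torus, and set $M_m=T'G(m)$. Here $\delta=D^*$. The roots are congruent to $1$ modulo $\varpi^m$ on $T'$, so $M_m/G(2m)$ is abelian. In its $p$-torsion subgroup, each of the first $s$ coordinates runs through $(1+\varpi^{2m/p}\OO)/(1+\varpi^{2m}\OO)$, and each of the others takes $q^m$ values. This subgroup has order $q^{(D+s-2s/p)m}$, and so has the largest elementary abelian quotient.

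Assume now $p=2$ and $G=Sp_{2l}$. Take $M_m=G(m)$, so that $\delta=D$. Let $Q$ be the split quadratic form whose polar form is the symplectic form. For $g\in G(\OO)$, we can write:
\[Q(gu)-Q(u)=\sum_{i=1}^{2l}c_i(g)u_i^2,\qquad c_j(gh)=c_j(h)+\sum_ic_i(g)h_{ij}^2.\]
Hence $c=(c_i)$ induces a homomorphism $G(m)\to(\varpi^m\OO/\varpi^{3m}\OO)^{2l}$. On a long root subgroup, $c$ is the root coordinate, so $c$ maps $G(2m)$ onto $(\varpi^{2m}\OO/\varpi^{3m}\OO)^{2l}$. Together with the projection on $G(m)/G(2m)$, we get an elementary abelian quotient of order $q^{(D+2l)m}$.

Assume finally $p=2$ and $G=Spin_{2l+1}$. Let $M_m$ be the inverse image of $Sp_{2l}(m)$. By lemma \ref{iso}, $\delta=2l^2-\frac12$ and $[M_m:M_{2m}]=q^{\delta m}$. We use the same homomorphisms as in the previous case. The long root coordinates of $Sp_{2l}$ now run through the squares, so $c(M_{2m})$ has order at least $q^{lm}$. The quotient has order at least $q^{(\delta+l)m}$. $\Box$

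For large $m$, $K$ contains the product of $M_m$ by a fixed compact open subgroup at the other places. Set $j=\lfloor\kappa x/(2\kappa+2)\rfloor$, and choose $m$ maximal such that this product has index at most $p^{x-j}$. It has an elementary abelian quotient of rank $r\geq\kappa(x-j)-O(1)$, which has at least $p^{j(r-j)}$ subgroups of index $p^j$. Therefore $\log_ps_n(K)\geq\gamma x^2-O(x)$.

\subsection{Level and index}

For the upper bound we may enlarge $K$, and assume $K=\prod_vK_v$. At almost all places, $K_v$ is the group of points of a reductive model over $\OO_v$. By Hensel's lemma, such a model comes from its special fibre, so $G$ is constant at $v$ and $K_v=G(\OO_v)$. We call these places good, and we denote by $q_v$ the order of the residue field.

At a good place, let $K_v(m)$ be the principal congruence subgroup of level $m$. At the other places, define it through an embedding of $K_v$ in some $GL_d(\OO_v)$. The next two lemmas adapt the comparison between level and index found in \cite{lub} and \cite{ans}; the use of $\beta$ removes the restrictions on the type.

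\begin{lemme}\label{lev}
There is a constant $c$, independent of $v$, such that:
\begin{itemize}
\item[(i)] if $H^+$ and $H^-$ are open subgroups of $K_v$ of indices $n^+$ and $n^-$, the closure of $[H^+,H^-]$ contains $K_v(m)$ for some $m\geq1$ with $q_v^m\leq(q_vn^+n^-)^c$;
\item[(ii)] for almost all $v$, $K_v'$ is dense in $K_v$, and every proper open subgroup of $K_v$ has index at least $\sqrt{q_v}$.
\end{itemize}
\end{lemme}

We use the local notations, with $q=q_v=p^f$. Let $L$ be a lattice in $\operatorname{Lie}(\HH_\natural)$, and let $L'$ be the lattice spanned by $\beta(L,L)$. In $F_0$-analytic charts of $\HH_\natural(F_0)$ and $G(F)$, the lattices $\varpi^{Pi}L$ and $\varpi^{Pi}L'$ define open subgroups $N(i)$ and $\tilde N(i)$ of $K_v$, for $i$ at least some $i_0$. The successive quotients are $L/\varpi^PL$ and $L'/\varpi^PL'$, and the commutator $N(i)\times N(j)\to\tilde N(i+j)$ induces $\beta$ on them. At a good place, lemma \ref{iso} allows us to take the standard lattices, $i_0=1$ and $\tilde N(i)=K_v(Pi)$.

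Let $u_i^\pm$ be the $\FF_p$-codimension of the image of $H^\pm\cap N(i)$ in $L/\varpi^PL$. We have $\sum_iu_i^\pm\leq\log_pn^\pm$. Suppose that $[H^+,H^-]\cap\tilde N(m)$ does not map onto $L'/\varpi^PL'$. Its image is then killed by the trace of a nonzero $\FF$-linear form $\xi$. The trace of $\xi\circ\beta$ has rank at least $f$ over $\FF_p$, so $u_i^++u_{m-i}^-\geq f$ for $i_0\leq i\leq m-i_0$. Summing, we get $m<2i_0+\log_q(n^+n^-)$. For every larger $m$, the closure of $[H^+,H^-]$ therefore contains $\tilde N(m)$. This proves (i), since only finitely many places are not good.

For (ii), let $v$ be good and $q$ large. A linear form on the Lie algebra which is fixed by $G(\FF)$ is fixed by $G$, because a proper subvariety of bounded degree has only $O(q^{D-1})$ rational points. Such a form kills the root spaces and the brackets, hence is zero. Going down the congruence filtration, we deduce that the normal closure of $G(\FF)$ is dense in $K_v$.

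As $G(\FF)$ is perfect, $K_v'$ is dense. Moreover, $G(\FF)$ acts nontrivially on the cosets of any proper open subgroup. By \cite{ls}, its nontrivial complex representations have degree at least $(q-1)/2$ for large $q$. $\Box$

Order the places. For an open subgroup $H$ of $K$, let $H_v^+$ be the projection on $K_v$ of $H\cap\prod_{v'\geq v}K_{v'}$, and define $H_v^-$ with the opposite order. The $H_v^+$ are the successive quotients of a normal series of $H$, and:
\begin{equation}\label{prod}
\prod_v[K_v:H_v^+]=\prod_v[K_v:H_v^-]=[K:H].
\end{equation}

\begin{lemme}\label{glob}
There is a list of $n^{O(1)}$ quotients $\Pi=\prod_{v\in\Sigma_0}K_v/K_v(m_v)$, with $|\Pi|\leq n^{O(1)}$ and $|\Sigma_0|=O(x/\log x)$, such that every open subgroup of $K$ of index at most $n$ is the inverse image of a subgroup of one of them.
\end{lemme}

The group $H$ contains $[H_v^+,H_v^-]$ for every $v$. Let $\Sigma_0$ consist of the exceptions to lemma \ref{lev}(ii) and of the places where $H_v^+$ or $H_v^-$ is proper. Outside $\Sigma_0$, $H$ contains $K_v$. By lemma \ref{lev} and (\ref{prod}), we have $\prod_{v\in\Sigma_0}q_v=O(n^4)$, and $H$ contains groups $K_v(m_v)$, $v\in\Sigma_0$, with $\prod q_v^{m_v}\leq n^{O(1)}$.

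The field $k$ has $O(y)$ effective divisors of norm at most $y$, which bounds the length of the list. It also shows that only $O(\sqrt x)$ places have $q_v\leq\sqrt x$, while $\Sigma_0$ contains $O(x/\log x)$ other places. $\Box$

\subsection{The upper bound}

Let $\Pi$ be one of these quotients, and set $t=x/\log x$. By proposition \ref{fin}, with $N=O(x)$, we only have to consider a subgroup $M$ of $\Pi$, of index $p^b$ with $b$ real, and to show that $M/M'$ has at most $p^{\gamma x^2+O(xt)}$ subgroups of index at most $p^{x-b+O(t)}$.

Pull $M$ back to $\prod_{v\in\Sigma_0}K_v$. The group $M/M'$ then has a series whose factors are quotients of the abelianizations of the $M_v^+$.

For a prime $\ell\neq p$, an $\ell$-subgroup of $GL_d(\overline{\FF})$ is monomial, hence is generated by $2d$ elements. So the part of $M/M'$ prime to $p$ has rank $O(t)$, and has $p^{O(xt)}$ subgroups.

Let $A$ be the $p$-part of $M/M'$, and let $a_i$ be the dimension of $A^{p^{i-1}}/A^{p^i}$. The constant of proposition \ref{loc} can be chosen independent of $v$. With (\ref{prod}), we get a number $b'=b+O(t)$, $b'\geq b$, such that:
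\[a_1\leq\kappa b',\qquad\sum_ia_i\leq(\kappa+\tfrac14)b'.\]
By Birkhoff's formula (see \cite{but}) and duality, the number of subgroups of index $p^j$ in $A$ is:
\[\sum_{(j_i)}\prod_ip^{j_{i+1}(a_i-j_i)}\binom{a_i-j_{i+1}}{j_i-j_{i+1}}_p,\]
where $j_1\geq j_2\geq\cdots$ runs through the partitions of $j$. There are at most $2^j$ terms, and each is at most $4^jp^{\sum_ij_i(a_i-j_i)}$. Finally:
\begin{align*}
\sum_ij_i(a_i-j_i)&\leq(j_1-j_2)a_1+j_2\sum_ia_i-j_1^2\\
&\leq j_1(\kappa b'-j_1)+\tfrac14j_2b'\\
&\leq\gamma(b'+j_1)^2+2\gamma j_2b'\leq\gamma(b'+j)^2.
\end{align*}
We have used that the maximum of $j_1(\kappa y-(\kappa+1)j_1)$, for fixed $y$, is $\gamma y^2$, and that $\gamma\geq\frac18$. Since $b'+j\leq x+O(t)$, this proves proposition \ref{adel}, and with it the theorem. $\Box$

\section{All subgroups of finite index}

Recall that the congruence kernel of $\Gamma$ is the kernel of the map from its profinite completion to its congruence completion.

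\begin{coro}
Assume that the congruence kernel of $\Gamma$ is finite. For every group $\Delta$ commensurable with $\Gamma$, we have:
\[\lim_{n\to\infty}\frac{\log_ps_n(\Delta)}{(\log_pn)^2}=\frac{\kappa^2}{4(\kappa+1)}.\]
\end{coro}

The group $\Delta$ has a normal subgroup $\Delta_0$, of finite index $m$, whose profinite completion is a group $K$ as in proposition \ref{adel}. A subgroup $H$ of $\Delta$ is generated by $H\cap\Delta_0$ and at most $\log_2m$ of its cosets. Hence:
\[s_{n/m}(\Delta_0)\leq s_n(\Delta)\leq(mn)^{\log_2m}s_n(\Delta_0).\]
$\Box$

By \cite{bms}, the corollary applies to $SL_d(\FF_q[t])$ for every $d\geq3$ and every $q$. More generally, it answers the question of \cite{sg} for every arithmetic lattice with finite congruence kernel. We refer to that paper for the cases in which this finiteness is known. Theorem \ref{main} does not depend on it.

\begin{thebibliography}{99}
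\bibitem{ans} M. Ab\'ert, N. Nikolov, B. Szegedy, Congruence subgroup growth of arithmetic groups in positive characteristic, Duke Math. J., vol. 117 (2003), pp. 367-383.
\bibitem{bg} Y. Barnea, R. Guralnick, Subgroup growth in some pro-$p$ groups, Proc. Amer. Math. Soc., vol. 130 (2002), pp. 653-659.
\bibitem{bms} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $SL_n$ ($n\geq3$) and $Sp_{2n}$ ($n\geq2$), Publ. Math. IHES, vol. 33 (1967), pp. 59-137.
\bibitem{but} L.M. Butler, Subgroup lattices and symmetric functions, Mem. Amer. Math. Soc., no. 539, 1994.
\bibitem{cgp} B. Conrad, O. Gabber, G. Prasad, Pseudo-reductive groups, Cambridge University Press, 2015 (2nd edition).
\bibitem{cou} F. Court\`es, On open normal subgroups of parahorics, arXiv:math/0502523, 2005.
\bibitem{dm} H. Derksen, V. Makam, Polynomial degree bounds for matrix semi-invariants, Adv. Math., vol. 310 (2017), pp. 44-63.
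\bibitem{glp} D. Goldfeld, A. Lubotzky, L. Pyber, Counting congruence subgroups, Acta Math., vol. 193 (2004), pp. 73-104.
\bibitem{hir} H. Hirai, Computing the degree of determinants via discrete convex optimization on Euclidean buildings, SIAM J. Appl. Algebra Geom., vol. 3 (2019), pp. 523-557.
\bibitem{king} A.D. King, Moduli of representations of finite-dimensional algebras, Quart. J. Math. Oxford, vol. 45 (1994), pp. 515-530.
\bibitem{kw} D.J. Kleitman, K.J. Winston, On the number of graphs without 4-cycles, Discrete Math., vol. 41 (1982), pp. 167-172.
\bibitem{ls} V. Landazuri, G.M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, J. Algebra, vol. 32 (1974), pp. 418-443.
\bibitem{lub} A. Lubotzky, Subgroup growth and congruence subgroups, Invent. Math., vol. 119 (1995), pp. 267-295.
\bibitem{ln} A. Lubotzky, N. Nikolov, Subgroup growth of lattices in semisimple Lie groups, Acta Math., vol. 193 (2004), pp. 105-139.
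\bibitem{neu} P.M. Neumann, Two combinatorial problems in group theory, Bull. London Math. Soc., vol. 21 (1989), pp. 456-458.
\bibitem{nvl} P.M. Neumann, M.R. Vaughan-Lee, An essay on BFC groups, Proc. London Math. Soc., vol. 35 (1977), pp. 213-237.
\bibitem{pink} R. Pink, Compact subgroups of linear algebraic groups, J. Algebra, vol. 206 (1998), pp. 438-504.
\bibitem{pra} G. Prasad, Strong approximation for semi-simple groups over function fields, Ann. of Math., vol. 105 (1977), pp. 553-572.
\bibitem{sg} A. Salehi Golsefidy, Counting lattices in simple Lie groups: the positive characteristic case, Duke Math. J., vol. 161 (2012), pp. 431-481.
\bibitem{sch} G. Schlichting, Operationen mit periodischen Stabilisatoren, Arch. Math., vol. 34 (1980), pp. 97-99.
\bibitem{sh} A. Shalev, Growth functions, $p$-adic analytic groups, and groups of finite coclass, J. London Math. Soc., vol. 46 (1992), pp. 111-122.
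\end{thebibliography}
\end{document}
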